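\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\g}{\gamma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\parindent=0pt
\parskip=3pt

\title[The Lane--Emden equation in planar convex domains]{On the Lane--Emden equation in planar convex domains and the uniqueness of positive solutions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification:} 35J61, 35A02, 35B09, 35E10, 30G20.}

\begin{abstract}
We prove that, for every $p>1$ and every bounded convex planar domain, the Dirichlet problem for $-\Delta u=u^p$ has exactly one positive solution, and that this solution is nondegenerate. This is the two-dimensional case of a conjecture which goes back to Gidas--Ni--Nirenberg, Kawohl and Dancer. No smoothness or symmetry of the domain is required. The main step is a pointwise comparison between the Hessian of an arbitrary positive solution and that of the ground state of a strip. It shows that $u^{-(p-1)/2}$ is always strictly convex, and it yields the control on the second eigenvalue which, for Liouville-type equations, comes from the Alexandrov--Bol isoperimetric inequality.
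\end{abstract}

\maketitle
{\bf Keywords}: Lane--Emden equation, Liouville-type equations, uniqueness, convex domains, power concavity.

\section{Introduction}
Let $\om\subset\R^2$ be a bounded domain and let $p>1$. We study the number of solutions of the Lane--Emden problem
\begin{equation}\label{LE}
-\Delta u=u^p\ \mbox{ in }\om,\qquad u>0\ \mbox{ in }\om,\qquad u=0\ \mbox{ on }\pa\om.
\end{equation}
Solutions are understood in the weak sense in $H^1_0(\om)$. If $\om$ is convex, they belong to $C^\infty(\om)\cap C^0(\ov\om)\cap H^2(\om)$, see \cite{GT} and \cite[Theorem 3.2.1.2]{Gris}. To a solution we attach the quadratic form
\begin{equation}\label{Q}
Q_u(\vp)=\int_\om\left(|\nabla\vp|^2-pu^{p-1}\vp^2\right)dx,\qquad \vp\in H^1_0(\om),
\end{equation}
and we denote its eigenvalues by $\mu_1<\mu_2\leq\dots$. Since $Q_u(u)<0$, we always have $\mu_1<0$.

Problem \eqref{LE} is the power-type counterpart of the Liouville equation $-\Delta w=2Ke^w$, which describes its concentration profiles as $p\to+\infty$ \cite{AG}. The uniqueness theory of the Liouville equation rests on the Alexandrov--Bol isoperimetric inequality, obtained for analytic subsolutions by Bandle \cite{Band} and for weak subsolutions with singular weights by Bartolucci and Castorina \cite{BC}. That inequality forces each nodal domain of the linearized problem to carry a definite mass, so that the second eigenvalue is positive for \emph{every} solution of subcritical mass. See \cite{Suz,BL,BJL}, and \cite{CZ,GM} for recent developments. This mechanism is not available for \eqref{LE}. Indeed $w=(p-1)\log u$ satisfies
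$$
-\Delta w=(p-1)\left(e^w+u^{-2}|\nabla u|^2\right),
$$
so it is a supersolution of the Liouville equation, and not a subsolution.

Uniqueness for \eqref{LE} holds in the disk \cite{GNN} and fails in dumbbell-shaped domains \cite{Dan}. It is a long-standing conjecture, originating in \cite{GNN} and formulated in \cite{Kaw,Dan}, that it holds in all convex domains. The conjecture was confirmed for domains close to a disk \cite{Zou}, for domains symmetric in two orthogonal directions \cite{Dan,DGP}, and for $p$ close to $1$ \cite{Lin,DGP}. For smooth convex domains and $p\geq p_0(\om)$ it was proved in \cite{DGIP}, by blow-up analysis and the a priori estimate of \cite{KS}. For general $p$, Lin \cite{Lin} proved that the \emph{least energy} solution in a smooth convex planar domain is unique. What has been missing is a way to exclude solutions of higher Morse index. Our main result is the following.

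\begin{theorem}\label{thm1}
Let $\om\subset\R^2$ be a bounded convex domain and let $p>1$. Then \eqref{LE} has exactly one solution. It is nondegenerate and has Morse index one, that is, $\mu_1<0<\mu_2$.
\end{theorem}

Theorem \ref{thm1} follows from an inequality valid for all solutions. In the isoperimetric approach one compares a solution with the radial one. Here we compare it with a solution on the opposite extreme among convex domains, the strip
$$
\Sigma=\R\times\left(-\tfrac\pi2,\tfrac\pi2\right).
$$
Let $\g=\frac{p-1}{2}$. In terms of $v=u^{-\g}$ the equation reads
\begin{equation}\label{veq}
v\Delta v=\tfrac{\g+1}{\g}|\nabla v|^2+\g ,
\end{equation}
and it is invariant under rigid motions and under the dilations $v\mapsto\lambda v(\cdot/\lambda)$.

\begin{proposition}\label{prstrip}
Problem \eqref{LE} has a solution $U$ on $\Sigma$, even in each variable, such that $V=U^{-\g}$ has positive definite Hessian and $\nabla V:\Sigma\to\R^2$ is a diffeomorphism.
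\end{proposition}

From now on $U$ is the solution constructed in Section \ref{sec2}.

\begin{definition}\label{defN}
We define a smooth field $N$ of positive definite symmetric matrices on $\R^2$ by
$$
N(\nabla V(y))=V(y)D^2V(y),\qquad y\in\Sigma.
$$
If $R_\theta$ is the rotation by the angle $\theta$, we set $N_\theta(q)=R_\theta N(R_\theta^Tq)R_\theta^T$.
\end{definition}

Since $V$ is even, $N_{\theta+\pi}=N_\theta$. By \eqref{veq}, all the matrices $N_\theta(q)$ have trace $\frac{\g+1}{\g}|q|^2+\g$.

\begin{theorem}\label{thm2}
Let $\om\subset\R^2$ be a bounded convex domain, let $u$ be any solution of \eqref{LE}, and let $v=u^{-\g}$. Then, for each $x\in\om$, the matrix $v(x)D^2v(x)$ belongs to the convex hull of $\{N_\theta(\nabla v(x)):0\leq\theta\leq\pi\}$. In particular $D^2v$ is positive definite in $\om$.
\end{theorem}

\begin{corollary}\label{co1}
Under the same assumptions, $u$ has exactly one critical point $x_0$, and the level sets $\{u=t\}$, $0<t<u(x_0)$, are convex curves of positive curvature. Moreover,
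$$
-D^2u(x_0)\geq\delta_p\,u(x_0)^p\,I,
$$
where $\delta_p>0$ does not depend on $\om$.
\end{corollary}

The existence of \emph{some} solution with $u^{-\g}$ convex is known, see \cite{Lin,LV}. The point of Theorem \ref{thm2} is that nothing is assumed about the energy or the Morse index of $u$.

The idea of the proof is as follows. By Proposition \ref{prstrip}, for each direction $\theta$ and each $x\in\om$ there is a translated and dilated copy of $U$, living on a strip of direction $\theta$, which agrees with $u$ to first order at $x$. The difference of the two Hessians is trace free, and it defines a generalized analytic function of $x$. The convexity of $\om$ forces its values near $\pa\om$ to lie in a half plane. Hence it has no zeros, by the argument principle. We then let $\theta$ vary.

The comparison with a family of solutions which realizes each first order jet exactly once goes back to Hopf \cite{Hopf}. We have taken it from G\'alvez and Mira \cite{GaMi}, and from Mira \cite{Mira}, who applied it to overdetermined problems. What is new here is that the family generated by $U$ has this property, and that with this choice the Dirichlet condition alone determines the winding number on a convex boundary. The count of nodal domains in Section \ref{sec2} is in the spirit of Cabr\'e and Chanillo \cite{CC}. To pass from Theorem \ref{thm2} to Theorem \ref{thm1} we deform the linearized operator into $\Delta_{\mathbb S^2}+2$, as in Hilbert's proof of Minkowski's inequality \cite{Hil}, and we apply Lin's boundary argument \cite{Lin} along the deformation.

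\begin{remark}
The method is two-dimensional, and it says nothing about the conjecture in higher dimension. Nor does it settle the corresponding multiplicity problem for $-\Delta w=\lambda e^w$, see Example 2 in Section \ref{sec5}.
\end{remark}

The paper is organized as follows. Section \ref{sec2} contains the proof of Proposition \ref{prstrip} and an approximation lemma. Theorem \ref{thm2} and Corollary \ref{co1} are proved in Section \ref{sec3}, and Theorem \ref{thm1} in Section \ref{sec4}. Section \ref{sec5} contains two examples about the Liouville equation.

\section{Preliminary estimates: the ground state of the strip and an approximation lemma.}\label{sec2}

Numerical subscripts on $U$, $V$ and $v$ denote partial derivatives, and $\nu$ is the outer unit normal. We will use two classical facts about nontrivial solutions of linear elliptic equations in a planar domain, with smooth leading coefficients and bounded lower order ones. First, they cannot vanish on an open set (unique continuation). Second, if the principal part is the Laplacian, then near each zero they are asymptotic to a nonzero homogeneous harmonic polynomial \cite{HW}.

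Let $\mathcal A$ be the three-dimensional space of vector fields $X(x)=\tau x+b$, with $\tau\in\R$ and $b\in\R^2$. If $u>0$ solves $-\Delta u=u^p$ and $v=u^{-\g}$, we set
\begin{equation}\label{ZX}
Z_X=X\cdot\nabla u+\frac\tau\g\,u=-\frac{u^{\g+1}}{\g}\left(X\cdot\nabla v-\tau v\right),\qquad X\in\mathcal A .
\end{equation}
By the invariance under translations and dilations, $\Delta Z_X+pu^{p-1}Z_X=0$.

The existence part of the next lemma is well known. We include the argument since we need its by-products.

\begin{lemma}\label{lemU}
There is a solution $U\in H^1_0(\Sigma)\cap C^3(\ov\Sigma)$ of \eqref{LE} on $\Sigma$ such that:\\
$(i)$ $U$ is even in each variable, $x_iU_i<0$ in $\Sigma\cap\{x_i\neq0\}$ for $i=1,2$, and $\pa_\nu U<0$ on $\pa\Sigma$;\\
$(ii)$ $Q_U(\vp)\geq0$ for all $\vp\in H^1_0(\Sigma)$ with $\int_\Sigma U^p\vp=0$;\\
$(iii)$ $U+|\nabla U|+|D^2U|\leq Ce^{-|x_1|/2}$;\\
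$(iv)$ there is $C_0>0$ such that
\begin{equation}\label{model}
U_{11}\geq\frac{U_1^2}{2U}-C_0\,U\left(U^{2\g}+|\nabla U|^{\frac{2\g}{\g+1}}\right)\quad\mbox{in }\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
We minimize $\int_\Sigma|\nabla w|^2$ among the functions $w\in H^1_0(\Sigma)$ with $\|w\|_{p+1}=1$. By Steiner symmetrization there is a minimizing sequence $w_j\geq0$ which is even and nonincreasing in $|x_1|$ and in $|x_2|$. It is bounded in $H^1$ by the Poincar\'e inequality. On $S_m=\Sigma\cap\{m<x_1<m+1\}$, $m\geq1$, monotonicity gives $\int_{S_m}w_j^{p+1}\leq\frac1m$. Summing the Sobolev inequalities on the sets $S_m$, we find
$$
\int_{\Sigma\cap\{|x_1|>M\}}w_j^{p+1}\leq CM^{-\frac{p-1}{p+1}}\|w_j\|^2_{H^1}.
$$
Hence a minimizer exists, and a multiple $U$ of it solves \eqref{LE}. Property $(ii)$ is the second order condition for a minimum. By elliptic estimates, $U\to0$ at infinity and $U\in C^{3,\alpha}(\ov\Sigma)$ for $0<\alpha<\min\{1,p-1\}$. Property $(i)$ follows from the strong maximum principle applied to $U_1$ and $U_2$, and from Hopf's lemma.

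Let $t_k\to+\infty$ and $W_k(x)=U(x_1+t_k,x_2)/U(t_k,0)$. By Harnack's inequality along the axis and by the monotonicity in $|x_2|$, the sequence $W_k$ is locally bounded in $\ov\Sigma$. Moreover $-\Delta W_k=U(t_k,0)^{p-1}W_k^p$. By the Schauder estimates, a subsequence converges in $C^3_{\rm loc}(\ov\Sigma)$ to a positive harmonic function which vanishes on $\pa\Sigma$. Such a function has the form $(Ae^{x_1}+Be^{-x_1})\cos x_2$. The limit is nonincreasing in $x_1$ and equals $1$ at the origin, so it is $e^{-x_1}\cos x_2$. Since the sequence $t_k$ was arbitrary, $\pa_1\log U(t,0)\to-1$ as $t\to+\infty$, and $(iii)$ follows.

The functions $W_k$, $\pa_1W_k$ and $\pa_{11}W_k$ vanish on $\pa\Sigma$ and converge in $C^1$ up to the boundary. Therefore their ratios converge as well, that is,
$$
U_1^2/U^2\to1,\qquad U_{11}/U\to1\qquad\mbox{as }|x_1|\to\infty,
$$
uniformly in $x_2$. This gives \eqref{model} for $|x_1|\geq R$, with $R$ large. On $\{|x_1|\leq R\}$, Hopf's lemma shows that $U_1/U$ and $U_{11}/U$ are bounded and that the expression in parentheses in \eqref{model} has a positive lower bound. So \eqref{model} holds if $C_0$ is large.
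\end{proof}

{\it The Proof of Proposition \ref{prstrip}.}\\
We first show that $\det D^2V$ does not vanish. Suppose that $D^2V(y)\xi=0$ for some $y\in\Sigma$ and $\xi\neq0$. Let $X\in\mathcal A$ be determined by $X(y)=\xi$ and $\tau=\xi\cdot\nabla V(y)/V(y)$, and let $Z=Z_X$ be given by \eqref{ZX} with $u=U$. Since $\nabla(X\cdot\nabla V-\tau V)=D^2V\,X$, we have
\begin{equation}\label{sing}
Z(y)=0,\qquad\nabla Z(y)=0 .
\end{equation}
On each of the lines $\ell_\pm=\{x_2=\pm\frac\pi2\}$ we have $Z=(X\cdot\nu)\,\pa_\nu U$, and $X\cdot\nu$ is constant. So on each line $Z$ either vanishes identically or has a strict sign. If it vanishes on both, then $Z$ is a nonzero multiple of $U_1$. In particular $Z\not\equiv0$.

By a nodal domain of $Z$ we mean a component of $\{x\in\ov\Sigma:Z(x)\neq0\}$. We call it \emph{free} if it does not meet $\pa\Sigma$. A nodal domain which is not free contains $\ell_+$ or $\ell_-$, so there are at most two of these. The same terminology applies to all the functions $Z_Y$, $0\neq Y\in\mathcal A$. We claim that:

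$(*)$ \emph{If $D$ and $D'$ are disjoint, and each of them is a free nodal domain of some $Z_Y$, then $D\cup D'$ is dense in $\Sigma$.}

Indeed, by Lemma \ref{lemU}$(iii)$, the restriction of $Z_Y$ to a free nodal domain, extended by zero, belongs to $H^1_0(\Sigma)$, and $Q_U$ vanishes on it. A nontrivial combination $\vp$ of the two restrictions satisfies $\int U^p\vp=0$ and $Q_U(\vp)=0$. By Lemma \ref{lemU}$(ii)$ it minimizes $Q_U$ under this constraint, so $\Delta\vp+pU^{p-1}\vp=cU^p$ for some $c\in\R$. If $\vp$ vanished on an open set, we would get $c=0$, and then $\vp\equiv0$ by unique continuation. This proves $(*)$.

By \eqref{sing}, there are four short segments issuing from $y$ on which, in cyclic order, $Z$ has alternating signs. Let $D_1,\dots,D_4$ be the nodal domains which contain them. If $D_1=D_3$, then $D_1\cup\{y\}$ contains a Jordan curve which separates the second segment from the fourth. In this case $D_2\neq D_4$, and one of these two domains lies inside the curve and is therefore free. The same holds with the two pairs interchanged. We distinguish two cases.

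{\it Case 1: $Z$ does not take both signs on $\pa\Sigma$.} We may assume that $Z\leq0$ on $\pa\Sigma$ and that $Z>0$ in $D_1$ and $D_3$. These two domains are then free. If $D_1\neq D_3$, we contradict $(*)$, since their union misses $D_2$. If $D_1=D_3$, we contradict $(*)$ by using $D_1$ and the enclosed one of $D_2$, $D_4$, since their union misses the other one.

{\it Case 2: $Z$ has opposite signs on $\ell_+$ and $\ell_-$.} Either the four domains $D_i$ are distinct, or one of them is enclosed as above. In both situations $Z$ has a free nodal domain $D$. This domain must meet the axis $\{x_2=0\}$. Otherwise it would lie in one half of the strip, say the upper one. Then $D$ and its mirror image would violate $(*)$, since both would miss a neighbourhood of $\ell_+$. We reach a contradiction by showing that each nodal domain which meets the axis also meets $\pa\Sigma$.

Suppose that $\tau=0$. Up to a change of sign, $Z=b_1U_1+b_2U_2$ with $b_2<0$. If $Z(t,0)>0$, then Lemma \ref{lemU}$(i)$ gives $Z>0$ on $\{t\}\times[0,\frac\pi2]$. If $Z(t,0)<0$, it gives $Z<0$ on $\{t\}\times[-\frac\pi2,0]$.

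Suppose that $\tau\neq0$. Up to a constant factor and a reflection, $X=x-(a,s)$ with $s>\frac\pi2$. Let $P=(a,0)$ and $Z'=Z_{x-P}$. Then $Z'$ is even in $x_2$ and negative on $\pa\Sigma$, and $Z'(P)=U(P)/\g>0$. Since $Z=Z'-sU_2$, we have
$$
Z\geq Z'\ \mbox{ for }x_2\geq0,\qquad Z\leq Z'\ \mbox{ for }x_2\leq0 .
$$
By $(*)$, $Z'$ has at most one free nodal domain. Therefore $\{Z'>0\}$ is connected, and each component of $\{Z'<0\}$ meets $\pa\Sigma$. Let $x$ be a point of the axis, so that $Z(x)=Z'(x)$.

If $Z(x)<0$, we join $x$ to $\pa\Sigma$ by a path in $\{Z'<0\}$, and we fold this path into the lower half of the strip. Along the folded path $Z\leq Z'<0$. If $Z(x)>0$, we join $x$ to $P$ by a path in $\{Z'>0\}$, and we fold it into the upper half, where $Z\geq Z'>0$. We then continue along the vertical segment from $P$ to $\ell_+$, on which
$$
Z=(x_2-s)U_2+U/\g>0 .
$$
This concludes Case 2.

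Thus $\det D^2V\neq0$ in $\Sigma$. Since $V$ has a minimum at the origin, $D^2V$ is positive definite there, and hence everywhere. So $\nabla V$ is an injective local diffeomorphism. By Lemma \ref{lemU}$(iii)$, for each $q\in\R^2$ the function $V(y)-q\cdot y$ tends to $+\infty$ at $\pa\Sigma$ and at infinity. It therefore has a critical point, and $\nabla V$ is onto. \qed

\medskip

The boundary argument of Section \ref{sec3} requires a smooth boundary of positive curvature. A solution which is not yet known to be nondegenerate need not persist when the domain is smoothed. It does persist if we allow a small source supported in a prescribed disk.

\begin{lemma}\label{lemapp}
Let $u$ solve \eqref{LE} in a bounded convex domain $\om$, and let $B\Subset\om$ be a disk. Then there are smooth convex domains $\om_k\subset\om$ with positively curved boundary, which exhaust $\om$, functions $g_k\in C^\infty_c(B)$, and functions $u^k\in C^2(\ov{\om_k})\cap C^\infty(\om_k)$ such that
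$$
-\Delta u^k=(u^k)^p+g_k\geq0,\quad u^k>0\ \mbox{ in }\om_k,\qquad u^k=0\ \mbox{ on }\pa\om_k,
$$
and $u^k\to u$ in $C^2_{\rm loc}(\om)$.
\end{lemma}

\begin{proof}
Choose any increasing exhaustion $\om_k$ of the required type. Let $\mathcal X$ be the space of continuous functions on $\ov\om$ which vanish on $\pa\om$. Let $G$ and $G_k$ be the Green operators of $\om$ and $\om_k$, where $G_kf$ is extended by zero. The operator $G$ is compact on $\mathcal X$. The operator $G-G_k$ is positive, so by the maximum principle
$$
\|G-G_k\|\leq\|G1-G_k1\|_\infty\leq\sup_{\ov\om\setminus\om_k}G1\to0 .
$$
The operator $Tw=w-G(pu^{p-1}w)$ is Fredholm of index zero on $\mathcal X$. Its range consists of the functions $w$ with $\int u^{p-1}\vp w=0$ for all $\vp\in\ker T$. In particular, $Gg$ lies in the range if and only if $\int g\vp=0$ for all $\vp\in\ker T$.

Fix $0\leq\chi\in C_c^\infty(B)$, $\chi\not\equiv0$, and set $E=\{\chi\vp:\vp\in\ker T\}$. By unique continuation, $\int\chi\vp^2>0$ for $0\neq\vp\in\ker T$. Hence $G(E)$ is a complement of the range of $T$. Let $\mathcal X_1$ be a closed complement of $\ker T$. The $C^1$ map
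$$
\mathcal F:(u+\mathcal X_1)\times E\to\mathcal X,\qquad \mathcal F(w,g)=w-G(w_+^p+g),
$$
vanishes at $(u,0)$ and has an invertible differential there. The maps $\mathcal F_k$ defined with $G_k$ in place of $G$ converge to $\mathcal F$ in $C^1$ on bounded sets. By the contraction principle, for $k$ large $\mathcal F_k$ has a zero $(u^k,g_k)$, and $(u^k,g_k)\to(u,0)$. As $E$ is finite dimensional, $g_k\to0$ with all its derivatives. Since $u$ has a positive lower bound on $B$, we have $(u^k)_+^p+g_k\geq0$ for $k$ large, and so $u^k>0$ in $\om_k$. The remaining assertions follow from the Schauder estimates.
\end{proof}

\section{The proof of Theorem \ref{thm2} and Corollary \ref{co1}.}\label{sec3}

We will use the similarity principle, see \cite[Chapter III]{Vek}. \emph{If $\zeta$ is a complex valued $C^1$ function on a bounded planar domain and $|\pa_{\bar z}\zeta|\leq C|\zeta|$, then $\zeta=e^{\omega}H$ with $\omega$ continuous and $H$ holomorphic.} Consequently, if the inequality holds locally in a domain and $\zeta\not\equiv0$, then the zeros of $\zeta$ are isolated and $\zeta$ has positive winding number around each of them.

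{\bf The proof of Theorem \ref{thm2}.}\\
For a smooth positive function $u$ and $v=u^{-\g}$, we define
\begin{equation}\label{sigma}
\sigma^\theta=D^2v-\frac{N_\theta(\nabla v)}{v},\qquad
\zeta_\theta=\tfrac12\left(\sigma^\theta_{11}-\sigma^\theta_{22}\right)-i\sigma^\theta_{12}.
\end{equation}
Wherever $-\Delta u=u^p$, equation \eqref{veq} shows that $\sigma^\theta$ is trace free. At such points $\sigma^\theta$ is determined by $\zeta_\theta$, and
\begin{equation}\label{realpart}
{\rm Re}\left(e^{2i\theta}\zeta_\theta\right)=\sigma^\theta e_\theta\cdot e_\theta,\qquad e_\theta=(\cos\theta,\sin\theta).
\end{equation}
We keep the notation $\zeta_\theta$ for the given solution $u$, and we write $\zeta^k_\theta$ for the functions attached to the approximations $u^k$ of Lemma \ref{lemapp}. The proof has four steps.

{\bf Step 1.} \emph{On any open set where $-\Delta u=u^p$, we have $|\pa_{\bar z}\zeta_\theta|\leq C|\zeta_\theta|$ locally.}

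We fix $\theta$ and drop it from the notation, so that $V$ now denotes the rotated solution. We write $N_{ij,l}=\pa N_{ij}/\pa q_l$ and sum over $l$. Differentiating the identity $V_{ij}=N_{ij}(\nabla V)/V$, we obtain
$$
V^2V_{ijm}=N_{ij,l}(q)N_{lm}(q)-N_{ij}(q)q_m,\qquad q=\nabla V .
$$
Since $\nabla V$ is onto, the right hand side is symmetric in $j$ and $m$ for every $q\in\R^2$. On the other hand, \eqref{sigma} gives
$$
\pa_m\sigma_{ij}=v_{ijm}-\frac{1}{v^2}\left(N_{ij,l}N_{lm}-N_{ij}v_m\right)-\frac1v\,N_{ij,l}\,\sigma_{lm},
$$
where $N$ is evaluated at $\nabla v$. The first two terms are symmetric in $j$ and $m$. Therefore $|\pa_m\sigma_{ij}-\pa_j\sigma_{im}|\leq C|\sigma|$ locally. As $\sigma$ is trace free, $\zeta=\sigma_{11}-i\sigma_{12}$ and
$$
2\pa_{\bar z}\zeta=(\pa_2\sigma_{21}-\pa_1\sigma_{22})+i(\pa_2\sigma_{11}-\pa_1\sigma_{12}),
$$
which proves the claim.

{\bf Step 2.} \emph{For each $k$ there is a neighbourhood of $\pa\om_k$ in $\om_k$ where}
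\begin{equation}\label{half}
{\rm Re}\left(e^{2i\theta}\zeta^k_\theta\right)>0\quad\mbox{for all }\theta .
\end{equation}

In this step we write $u$ for $u^k$. Fix $x\in\om_k\setminus\ov B$ and $e=e_\theta$. Let $y\in\Sigma$ and $\lambda>0$ be determined by $R_\theta\nabla V(y)=\nabla v(x)$ and $\lambda V(y)=v(x)$, and set
\begin{equation}\label{osc}
\widetilde V(\xi)=\lambda V\left(y+\lambda^{-1}R_\theta^T(\xi-x)\right),\qquad\widetilde U=\widetilde V^{-1/\g}.
\end{equation}
The function $\widetilde V$ lives on a strip parallel to $e$ and satisfies $\widetilde VD^2\widetilde V=N_\theta(\nabla\widetilde V)$. It agrees with $v$ to first order at $x$. Hence $\widetilde U$ agrees with $u$ to first order at $x$, and
$$
\sigma^\theta(x)=D^2v(x)-D^2\widetilde V(x)=\g\,u(x)^{-\g-1}\left(D^2\widetilde U(x)-D^2u(x)\right).
$$
Inequality \eqref{model} is invariant under the scaling $U\mapsto\lambda^{-1/\g}U(\cdot/\lambda)$, since each term is multiplied by $\lambda^{-2-1/\g}$. So it holds for $\widetilde U$ in the direction $e$. As $u$ and $\nabla u$ are bounded, we get
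$$
\pa_{ee}\widetilde U(x)\geq\frac{(\pa_eu(x))^2}{2u(x)}-Cu(x),
$$
with $C$ independent of $x$ and $\theta$.

Suppose that the claim fails. By \eqref{realpart} there are points $x_j\to\bar x\in\pa\om_k$ and unit vectors $e_j\to e$ such that
\begin{equation}\label{contra}
\pa_{e_je_j}u(x_j)\geq\frac{(\pa_{e_j}u(x_j))^2}{2u(x_j)}-Cu(x_j).
\end{equation}
The left hand side is bounded and $u(x_j)\to0$, so $\pa_eu(\bar x)=0$. By Hopf's lemma $\nabla u(\bar x)\neq0$, and so $e$ is tangent to $\pa\om_k$ at $\bar x$. If $\kappa>0$ is the curvature at that point, then $\pa_{ee}u(\bar x)=-\kappa|\nabla u(\bar x)|<0$. However \eqref{contra} gives $\pa_{ee}u(\bar x)\geq0$, a contradiction.

{\bf Step 3.} \emph{For each $\theta$, the function $\zeta_\theta$ has no zeros in $\om$.}

We first observe that:

$(**)$ \emph{If $\zeta^k_\theta$ has no zeros in $\ov B$, then it has no zeros in $\om_k$.}

Indeed, $|\pa_{\bar z}\zeta_\theta^k|\leq C|\zeta_\theta^k|$ holds locally in $\om_k$. This is Step 1 outside $\ov B$, and it is trivial near $\ov B$, where $\zeta^k_\theta$ is smooth and does not vanish. By \eqref{half}, $\zeta^k_\theta$ has no zeros near $\pa\om_k$, and its winding number along the inner parallel curves close to $\pa\om_k$ is zero. Since each zero would give a positive contribution to this number, $(**)$ follows.

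Next, $\zeta_\theta\not\equiv0$. Otherwise $vD^2v=N_\theta(\nabla v)$ in $\om$. Fix $x\in\om$ and define $\widetilde V$ by \eqref{osc}. Along the line $x+\R e_\theta$, the pairs $(v,\nabla v)$ and $(\widetilde V,\nabla\widetilde V)$ solve the same system of ordinary differential equations with the same data at $x$, so they coincide. But $\widetilde V$ is finite on the whole line, while $v\to+\infty$ at $\pa\om$.

We can therefore choose a disk $B\Subset\om$ with $\zeta_\theta\neq0$ on $\ov B$, and apply Lemma \ref{lemapp} with this disk. We have $\zeta^k_\theta\to\zeta_\theta$ locally uniformly, so by $(**)$ the function $\zeta_\theta^k$ has no zeros for $k$ large. By Step 1, a zero of $\zeta_\theta$ would be isolated and would have positive winding number. It would then produce a zero of $\zeta^k_\theta$ for $k$ large. This proves the claim.

{\bf Step 4.}\\
We apply Lemma \ref{lemapp} once more, with an arbitrary disk $B$. By Step 3, $|\zeta_\theta(x)|$ has a positive lower bound for $(x,\theta)\in\ov B\times[0,\pi]$. Hence, by $(**)$, for $k$ large we have $\zeta^k_\theta(x)\neq0$ for all $x\in\om_k$ and all $\theta$. The winding number about the origin of the closed curve
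$$
[0,\pi]\ni\theta\mapsto\zeta^k_\theta(x)
$$
is then independent of $x\in\om_k$. By \eqref{half} it equals $-1$. Letting $k\to\infty$ and using Step 3, we see that for each $x\in\om$ the curve $\theta\mapsto\zeta_\theta(x)$ has winding number $-1$. In particular the origin belongs to its convex hull. Since the matrices $\sigma^\theta(x)$ are trace free, a convex combination of them vanishes. By \eqref{sigma}, this is the assertion of the theorem. \qed

\medskip

{\bf The proof of Corollary \ref{co1}.}\\
The first two assertions hold because $D^2v$ is positive definite and $v\to+\infty$ at $\pa\om$. At the critical point we have $vD^2v=-\g u^{-p}D^2u$. Each matrix $N_\theta(0)$ has the same eigenvalues as $N(0)$. So the last assertion holds with $\g\delta_p$ equal to the smallest eigenvalue of $N(0)$. \qed

\section{Application to the uniqueness problem.}\label{sec4}

The next two lemmas contain the boundary argument of \cite{Lin}, in a form which does not require smoothness. An arc of a closed curve is allowed to be empty or to be the whole curve.

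\begin{lemma}\label{lemsign}
Let $D$ be a bounded convex domain and $\vp\in H^2(D)\cap H^1_0(D)$, or let $D$ be a smooth Jordan domain and $\vp\in C^1(\ov D)$ with $\vp=0$ on $\pa D$. Assume that $\{\vp>0\}$ and $\{\vp<0\}$ are connected. Then there is an arc $\Gamma\subset\pa D$ such that $\pa_\nu\vp\geq0$ a.e. on $\Gamma$ and $\pa_\nu\vp\leq0$ a.e. on $\pa D\setminus\Gamma$.
\end{lemma}

\begin{proof}
Almost every point $x\in\pa D$ with $\pa_\nu\vp(x)\neq0$ is the endpoint of a segment in $D$ on which $\vp$ has the sign of $-\pa_\nu\vp(x)$. This is clear in the smooth case. In the convex case we use the rays from a fixed interior point. They are transversal to $\pa D$, and on almost every ray $\nabla\vp$ is absolutely continuous and tends to its trace $(\pa_\nu\vp)\nu$.

Let $A_+$ and $A_-$ be the sets of such points with $\pa_\nu\vp>0$ and $\pa_\nu\vp<0$. Two points of $A_+$ can be joined through $\{\vp<0\}$, and two points of $A_-$ through $\{\vp>0\}$. These paths are disjoint. By the Jordan curve theorem, no pair of points of $A_+$ separates a pair of points of $A_-$ on $\pa D$. Hence $A_+$ and $A_-$ lie in complementary arcs.
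\end{proof}

\begin{lemma}\label{lemarc}
Let $K$ be a bounded convex domain and $\Gamma\subset\pa K$ an arc. There is $X\in\mathcal A$ such that $X\cdot\nu\geq0$ a.e. on $\Gamma$, $X\cdot\nu\leq0$ a.e. on $\pa K\setminus\Gamma$, and $X\cdot\nu\neq0$ a.e. on some nonempty open arc.
\end{lemma}

\begin{proof}
If $\Gamma$ or its complement has zero length, take $X=\pm(x-P)$ with $P\in K$. Otherwise, choose a supporting line at each endpoint of $\Gamma$. If the two lines are parallel and distinct, let $X$ be a constant vector parallel to them. If they meet at a single point $P\notin\ov K$, take $X=\pm(x-P)$. In these two situations $X\cdot\nu$ vanishes on the contact sets of the lines, and it has opposite strict signs on the two remaining arcs. In all other situations the lines have a common point $P\in\pa K$, and either $\Gamma$ or its complement is contained in their union. Then $(x-P)\cdot\nu$ vanishes on that arc and is nonnegative everywhere. It is positive outside at most two segments, and we take $X=\pm(x-P)$.
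\end{proof}

\begin{proposition}\label{prmu}
If $u$ solves \eqref{LE} in a bounded convex domain $\om$, then $\mu_2>0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We construct a suitable exhaustion of $\om$. By Theorem \ref{thm2}, and since $v\to+\infty$ at $\pa\om$, the map $q=\nabla v(x)$ is a diffeomorphism of $\om$ onto $\R^2$. Let $v^*(q)=x\cdot q-v(x)$ be the Legendre transform, so that
\begin{equation}\label{leg}
q\cdot\nabla v^*(q)-v^*(q)=v(x)>0,\qquad v^*(0)<0 .
\end{equation}
We write $h_K(q)=\sup_{x\in K}x\cdot q$ for the support function of a convex set $K$. For a unit vector $e$, the function
$$
r\mapsto \frac{v^*(re)}{r}=\sup_{x\in\om}\left(x\cdot e-\frac{v(x)}{r}\right),\qquad r>0,
$$
has positive derivative by \eqref{leg}, and it increases from $-\infty$ to $h_\om(e)$.

Let $K\Subset\om$ be a smooth convex domain with positively curved boundary. Since $h_K(e)<h_\om(e)$, the equation $v^*(re)=rh_K(e)$ has a unique solution $r=r(e)>0$, which depends smoothly on $e$. Thus
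$$
D=\{x\in\om:\ v^*(\nabla v(x))<h_K(\nabla v(x))\}
$$
is the preimage under $\nabla v$ of $\{re:|e|=1,\ 0\leq r<r(e)\}$. It is a smooth Jordan domain, and $K\subset D\Subset\om$ because $v>0$.

By \eqref{ZX}, for $X=\tau x+b$ we have
\begin{equation}\label{Zq}
Z_X=-\g^{-1}u^{\g+1}\left(b\cdot q+\tau v^*(q)\right).
\end{equation}
We identify the point of $\pa D$ where $q=r(e)e$ with the point of $\pa K$ whose outer normal $\nu_K$ is $e$. At that point $b\cdot q+\tau v^*(q)=r(e)\left(b\cdot e+\tau h_K(e)\right)$. Hence
\begin{equation}\label{Zbd}
Z_X|_{\pa D}\ \mbox{ is a negative function times }\ X\cdot\nu_K .
\end{equation}

{\bf Step 2.} We show that the second Dirichlet eigenvalue of $Q_u$ on $D$ is positive. Set
$$
\mathbf Z=u^{\g+1}\left(q,v^*(q)\right)\in\R^3\setminus\{0\},\qquad\Psi=\mathbf Z/|\mathbf Z| .
$$
By \eqref{Zq}, the components of $\mathbf Z$ span the space of the functions $Z_X$. The determinant formed by $(q,v^*)$ and its two partial derivatives is $v^*-q\cdot\nabla v^*\neq0$, so $\Psi$ is an immersion. It is injective because $v^*(re)/r$ is strictly increasing in $r$. Thus $\Psi$ embeds $\ov D$ into the unit sphere $\mathbb S^2$.

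For $\vp\in H^1_0(D)$ and $t\in[0,1]$ we define
$$
Q^1(\vp)=\int_{\Psi(D)}\left(|\nabla_{\mathbb S^2}h|^2-2h^2\right),\quad h=\frac{\vp}{|\mathbf Z|}\circ\Psi^{-1},\qquad Q^t=(1-t)Q_u+tQ^1 .
$$
Each $Q^t$ is the quadratic form of an operator $L_t=-{\rm div}(A_t\nabla\,\cdot)+c_t$ with smooth coefficients on $\ov D$, where $A_t$ is symmetric and positive definite, and $L_t=(1-t)L_0+tL_1$. Linear functions on $\mathbb S^2$ solve $\Delta_{\mathbb S^2}h+2h=0$, so $L_1Z_X=0$. Therefore
$$
L_tZ_X=0\qquad\mbox{for all }t\in[0,1]\mbox{ and }X\in\mathcal A .
$$
Let $\mu_2(t)$ be the second Dirichlet eigenvalue of $L_t$ on $D$. It depends continuously on $t$. The second eigenvalue of $-\Delta_{\mathbb S^2}$ on the whole sphere is $2$, and the complement of $\Psi(D)$ has interior points. So the second Dirichlet eigenvalue of $\Psi(D)$ is larger than $2$, and $\mu_2(1)>0$ by the min-max principle. It is thus enough to show that $\mu_2(t)$ never vanishes.

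Suppose that $\mu_2(t)=0$, and let $\vp$ be a corresponding eigenfunction. By Courant's theorem it has exactly two nodal domains. Green's formula gives
$$
\int_{\pa D}(A_t\nu\cdot\nu)\,\pa_\nu\vp\;Z_X\,d\ell=0\qquad\mbox{for all }X\in\mathcal A .
$$
By Lemma \ref{lemsign}, Lemma \ref{lemarc} and \eqref{Zbd}, we can choose $X$ so that the integrand does not change sign and $Z_X\neq0$ on an open arc. Then $\pa_\nu\vp=0$ on that arc. Extending $\vp$ by zero across it, we get $\vp\equiv0$ by unique continuation, a contradiction.

{\bf Step 3.} If $\mu_2<0$, then $Q_u$ is negative definite on a two-dimensional subspace of $C_c^\infty(\om)$. This contradicts Step 2, as we can take $K$ to contain the supports. Hence $\mu_2\geq0$.

Suppose that $\mu_2=0$, with eigenfunction $\vp$. Since $\om$ is convex, both $u$ and $\vp$ belong to $H^2(\om)$. So $Z_X\in H^1(\om)$, with trace $(\pa_\nu u)\,X\cdot\nu$, and Green's formula gives
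$$
\int_{\pa\om}\pa_\nu\vp\;\pa_\nu u\;X\cdot\nu\,d\ell=0\qquad\mbox{for all }X\in\mathcal A .
$$
A convex curve is twice differentiable almost everywhere, so $\om$ has an interior tangent disk at almost every boundary point. By Hopf's lemma, $\pa_\nu u<0$ a.e. on $\pa\om$. By Courant's theorem and Lemmas \ref{lemsign} and \ref{lemarc}, we conclude as above that $\pa_\nu\vp=0$ a.e. on an open arc. Across this arc, the extension of $\vp$ by zero is a weak solution of a linear equation with bounded potential. By unique continuation $\vp\equiv0$, a contradiction.
\end{proof}

{\bf The proof of Theorem \ref{thm1}.}\\
In view of Proposition \ref{prmu}, it remains to count the solutions. We endow $H^1_0(\om)$ with the scalar product $\langle w,\vp\rangle=\int\nabla w\cdot\nabla\vp$, and we let $\mathcal S$ be its unit sphere. The functional
$$
J(w)=\frac1{p+1}\int_\om w_+^{p+1}
$$
is of class $C^2$. Its gradient is the compact map $w\mapsto G(w_+^p)$, where $G$ is the Green operator. Let $\mathcal O=\{w\in\mathcal S:J(w)>0\}$. A point $w\in\mathcal O$ is critical for $J|_{\mathcal S}$ if and only if $G(w_+^p)=cw$ with $c=(p+1)J(w)$. In that case $w>0$, and $u=c^{-1/(p-1)}w$ solves \eqref{LE}. This is a bijection between the critical points in $\mathcal O$ and the solutions of \eqref{LE}. One solution is obtained by maximizing $J$ on $\mathcal S$.

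The Hessian of $J|_{\mathcal S}$ at such a point is the restriction of $-cQ_u$ to $u^\perp$. The bilinear form of $Q_u$ satisfies $Q_u(u,\vp)=(1-p)\langle u,\vp\rangle$. If we had $Q_u(\vp)\leq0$ for some $0\neq\vp\in u^\perp$, then $Q_u$ would be nonpositive on the span of $u$ and $\vp$, contrary to $\mu_2>0$. So $Q_u$ is positive on $u^\perp$. Being a compact perturbation of the squared norm, it is coercive there. Thus \emph{every} critical point in $\mathcal O$ is a nondegenerate local maximum.

Consider the gradient flow of $J|_{\mathcal S}$,
$$
\dot w=G(w_+^p)-(p+1)J(w)\,w .
$$
The vector field is $C^1$ and bounded on $\mathcal S$, so the flow is global, and it preserves $\mathcal O$ for $t\geq0$. Along an orbit in $\mathcal O$ the function $J$ is nondecreasing and bounded, so $\dot w(t_j)\to0$ for some sequence $t_j\to\infty$. By compactness, and since $J(w(t_j))\geq J(w(0))>0$, a subsequence of $w(t_j)$ converges to a critical point in $\mathcal O$. A nondegenerate local maximum is asymptotically stable, so the whole orbit converges to it.

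The basins of attraction of the critical points are therefore disjoint open sets which cover $\mathcal O$. Any two critical points are positive functions, so the normalized segment between them is a path in $\mathcal O$. This path must lie in a single basin, and hence the two points coincide. \qed

\section{Examples.}\label{sec5}

{\bf Example 1.}\\
For the Liouville equation the function $\zeta_\theta$ is a classical object. Let $-\Delta w=2K_0e^w$ with $K_0>0$, and let $v=e^{-w/2}$. Then
$$
v\Delta v=|\nabla v|^2+K_0,
$$
which, after rescaling, is the limit of \eqref{veq} as $p\to+\infty$. The functions $v=c|x-x_0|^2+\frac{K_0}{4c}$, $c>0$, correspond to the round metrics, which give the smooth equality cases in the Alexandrov--Bol inequality \cite{Band,BC}. They realize each first order jet exactly once, and the associated matrix is $N(q)=\frac12(|q|^2+K_0)I$. Formula \eqref{sigma} becomes
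$$
\zeta=2v_{zz}=-v\left(w_{zz}-\tfrac12w_z^2\right).
$$
In this case Step 1 in Section \ref{sec3} reduces to the fact that the Schwarzian derivative $w_{zz}-\frac12w_z^2$ of the developing map is holomorphic.

\medskip

{\bf Example 2.}\\
The convexity statement of Theorem \ref{thm2} does not carry over to the Dirichlet problem for the Liouville equation. Let $\om$ be a square, and let $w$ be any bounded solution of $-\Delta w=\lambda e^w$, $\lambda>0$, with $w=0$ on $\pa\om$. By odd reflection $w\in C^1(\ov\om)$, and $\nabla w$ vanishes at the corners. On an open side $w$ is smooth and $\pa_\nu w<0$, so $\pa_\nu w$ is not constant there. Let $e$ be the direction of that side and $v=e^{-w/2}$. Then $\pa_{ee}v=0$ on the side, while $\pa_{e\nu}v\neq0$ at some of its points. Near such a point $\det D^2v<0$, so $v$ is not convex.

\end{document}
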